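\documentclass[leqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth approximation and the Theorema Egregium]{Smooth approximation of $C^1$ surfaces and the Theorema Egregium in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^1$ surface in $\R^n$ with finite positive extrinsic curvature is locally a limit of smooth surfaces with uniformly bounded total absolute curvature. We deduce that its intrinsic metric has bounded curvature in the sense of Alexandrov and that Gauss's Theorema Egregium holds for it. This extends Pogorelov's theorem on surfaces of bounded extrinsic curvature from $\R^3$ to every codimension. The approximating surfaces solve linear elliptic equations whose coefficients are found by convex duality.
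\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Smooth approximation}

In the 1950s, A.~V.~Pogorelov singled out the $C^1$ surfaces in $\R^3$ whose spherical image has finite area, counted with multiplicity, and called them \textit{surfaces of bounded extrinsic curvature}. The Nash--Kuiper theorem \cite{Nas54,Kui55} shows that $C^1$ regularity alone does not tie the shape of a surface to its metric. Pogorelov's condition restores the connection: such a surface has bounded intrinsic curvature in the sense of Alexandrov, and Gauss's theorem holds for it. See \cite[Chapter IX]{Pog73} and the survey \cite{BS92}.

We address the problem of extending this theory to surfaces in $\R^n$ for all $n$. Let $f\colon X\to\R^n$ be a $C^1$ immersion of a connected surface without boundary. For $\xi\in S^{n-1}$, let $h_\xi=\xi\cdot f$ be the height function, and let $d\xi$ denote the invariant probability measure on the sphere. The \textit{total absolute curvature} \cite{CL57} and the \textit{positive extrinsic curvature} of a Borel set $E\subset X$ are
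\begin{align*}
\tau(E)&=2\pi\int\#\{x\in E: x\text{ is a critical point of }h_\xi\}\,d\xi,\\
\mu^+(E)&=2\pi\int\#\{x\in E: x\text{ is a strict local extremum of }h_\xi\}\,d\xi.
\end{align*}
Thus $\mu^+\leq\tau$. For $n=3$, Pogorelov's condition is the finiteness of $\tau$. Every $C^1$ surface is locally a graph, and we state our approximation theorem in that form.

\begin{thm}\label{thm:approx}
Let $\Omega\subset\R^2$ be open, and suppose that the graph of $u\in C^1(\Omega,\R^m)$ has locally finite positive extrinsic curvature. For each open disk $B\Subset\Omega$ there are smooth maps $u_k\colon B\to\R^m$ with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $u_k\to u$ in $W^{1,2}(B)$ and locally uniformly.
\item\label{item:det} $\det D^2(\eta\cdot u_k)\leq|\eta|^2\kappa_k$ for all $\eta\in\R^m$, where the functions $\kappa_k\geq0$ are continuous and $\kappa_k\,dx$ converges weakly to a Radon measure without atoms.
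\item The total absolute curvatures of the graphs of $u_k$ are uniformly bounded on each compact subset of $B$.
\end{enumerate}
\end{thm}

For $m=1$, approximation with controlled curvature is already the basis of Pogorelov's work. Related approximation problems for scalar functions are discussed in \cite{FS13}. The difficulty for $m\geq2$ is that one sequence must serve all the functions $\eta\cdot u$ at once. The scalar constructions use the order of the real line and are nonlinear, so applying them to each component gives no control of linear combinations.

The proof has three parts. First, we approximate scalar functions by solving a double obstacle problem. Second, we count saddle points in order to identify the positive extrinsic curvature of a scalar function with the positive part of its distributional Hessian determinant. Since that determinant is quadratic in the function, one measure then dominates the curvatures of almost all functions $\eta\cdot u$ with $|\eta|=1$.

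The third part is the main one. We obtain $u_k$ by solving a linear elliptic equation $a:D^2u_k=\nu$ with $|\nu|\leq2\sqrt{\kappa_k\det a}$, using the same matrix field $a$ for every component. Any solution satisfies the inequality in \ref{item:det}. If no choice of $a$ and $\nu$ gives a solution close to $u$, then convex duality produces a function on the surface that has a strict local maximum and is nevertheless supported from below by affine functions of the ambient space. The slopes of these affine functions give more height functions with local maxima than the surface can have.

\subsection{Intrinsic curvature}

Equip $X$ with the length metric $d_f$ induced by $f$. When this metric has bounded curvature in the sense of Alexandrov, we write $\omega$ for its curvature measure and $\omega^+$ for the positive part of $\omega$. Here bounded curvature is understood as a local property.

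\begin{thm}\label{thm:bic}
Let $n\geq3$ and let $f\colon X\to\R^n$ be a $C^1$ immersion with locally finite positive extrinsic curvature. Then $(X,d_f)$ is a surface of bounded curvature, and $\omega^+\leq\mu^+$.
\end{thm}

The proof gives an extrinsic formula for $\omega$, stated in \eqref{eq:omega}. It takes the familiar form when critical points are isolated. The \textit{index} $\ind(h,x)$ of an isolated critical point is the local degree of $\nabla h$ in a chart.

\begin{thm}[Theorema Egregium]\label{thm:gauss}
In the setting of Theorem~\ref{thm:bic}, suppose that almost every height function has only isolated critical points. Then
\[
\omega(E)=2\pi\int\sum_{x\in E,\ dh_\xi(x)=0}\ind(h_\xi,x)\,d\xi
\]
for every relatively compact Borel set $E\subset X$. In particular, this holds for every $C^1$ immersion with locally finite total absolute curvature.
\end{thm}

For smooth surfaces this is the Gauss equation averaged over normal directions, and for polyhedra it is due to Banchoff \cite{Ban67}. For $C^1$ surfaces with $n=3$ and $\tau$ finite, the two theorems go back to Pogorelov; see \cite{GHRS26} for a recent application. The weaker condition on $\mu^+$ was studied by Burago and Shefel \cite{Bur68,She75,BS92}, and we claim no novelty for $n=3$. To our knowledge the case $n\geq4$ was open, although we have not been able to consult the two-page note \cite{She75}. It does not follow formally by projecting to $\R^3$: the metric tensor is an average of those of the projections, but curvature depends nonlinearly on the metric.

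Other weak forms of Gauss's theorem assume extra differentiability. In codimension one, these include results for the classes $C^{1,\alpha}$ with $\alpha>2/3$ \cite{CDS12,Pak22} and $C^1\cap W^{5/3,3}$ \cite{NN26}. Surfaces with square integrable second fundamental form are treated in all codimensions in \cite{MS95}. Our hypothesis implies none of these conditions.

Theorem~\ref{thm:bic} turns inequalities from Alexandrov's theory into extrinsic ones. We record two instances.

\begin{cor}\label{cor:iso}
In the setting of Theorem~\ref{thm:bic}, every closed Jordan domain $D\subset X$ with boundary of finite length $\ell$ satisfies
\[
\ell^2\geq2\bigl(2\pi-\mu^+(D)\bigr)\Area(D).
\]
\end{cor}

\begin{cor}\label{cor:saddle}
If $f\colon X\to\R^n$ is a $C^1$ immersion and no height function has a strict local extremum, then $(X,d_f)$ is locally $\mathrm{CAT}(0)$.
\end{cor}

The second corollary is the $C^1$ case of Shefel's conjecture on saddle surfaces \cite{PS19,Koh26}, which Shefel proved for graphs in $\R^3$ \cite{She64}. Our argument uses the continuity of the tangent plane, and we make no claim about surfaces that are only Lipschitz or continuous.

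\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes notation and collects background. Scalar functions are treated in Sections~\ref{sec:scalar} and~\ref{sec:hessian}. Section~\ref{sec:vector} contains the duality argument and the proof of Theorem~\ref{thm:approx}. The results on intrinsic curvature are proved in Section~\ref{sec:intrinsic}, and Section~\ref{sec:examples} gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Lebesgue measure is denoted by $|E|$. Weak convergence of measures is tested against continuous functions with compact support. For matrices, $S:T=\sum S_{ij}T_{ij}$, and $\sym S$ is the symmetric part of $S$. Pointwise bounds on $Du$ refer to the operator norm. We fix standard mollifiers $\rho_t$ supported in $B(0,t)$.

\subsection{Height functions of graphs}

For $v\in C^1(\Omega)$ and $p\in\R^2$, put $v^p(x)=v(x)-p\cdot x$. Define
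\[
M_v(E)=\int_{\R^2}\#\{x\in E: x\text{ is a strict local extremum of }v^p\}\,dp.
\]
The pairs $(x,p)$ being counted form a Borel set, so the integrand is measurable. Each such pair satisfies $p=\nabla v(x)$. Hence $M_v(\{\nabla v\in N\})=0$ whenever $|N|=0$, and in particular $M_v$ has no atoms.

The \textit{very weak Hessian determinant} \cite{Iwa01} of $v$ is the distribution
\begin{equation}\label{eq:weakdet}
\Lambda_v=\partial_1\partial_2(\partial_1v\,\partial_2v)-\tfrac12\partial_2^2\bigl((\partial_1v)^2\bigr)-\tfrac12\partial_1^2\bigl((\partial_2v)^2\bigr).
\end{equation}
It equals $\det D^2v$ for smooth $v$ and is continuous under $W^{1,2}$ convergence.

Let $u\in C^1(\Omega,\R^m)$ and write $u_\eta=\eta\cdot u$. We identify the graph of $u$ with $\Omega$. Its height function in the direction $(-p,\eta)$ is $u_\eta^p$. Let $\gamma$ be the standard Gaussian measure on $\R^m$. Replacing the average over the sphere by a Gaussian average gives
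\begin{equation}\label{eq:mu}
\mu^+(E)=\int_{\R^m}\int_Ee^{-|\nabla u_\eta|^2/2}\,dM_{u_\eta}\,d\gamma(\eta).
\end{equation}
If $u$ is smooth, the integral of the Gaussian curvature of the graph over $E$ is
\begin{equation}\label{eq:smooth}
\omega(E)=\int_{\R^m}\int_Ee^{-|\nabla u_\eta|^2/2}\det D^2u_\eta\,dx\,d\gamma(\eta).
\end{equation}
This follows from the Gauss equation and the identity
\[
\int e^{-|Du^T\eta|^2/2}\,\eta\eta^T\,d\gamma(\eta)=\frac{(I+Du\,Du^T)^{-1}}{\sqrt{\det(I+Du^TDu)}}.
\]
By the area formula, $\tau(E)$ is given by \eqref{eq:smooth} with $|\det D^2u_\eta|$ in place of $\det D^2u_\eta$.

\subsection{Admissible sequences}

Let $B\Subset\Omega$ be an open disk. A sequence of smooth maps $u_k\colon B\to\R^m$ is \textit{admissible for $u$} if $u_k\to u$ in $W^{1,2}(B)$ and condition \ref{item:det} of Theorem~\ref{thm:approx} holds.

Call a line \textit{good} if $u_k\to u$ in $W^{1,2}$ on its intersection with $B$. On a segment of a good line, the maps converge uniformly and the lengths of their graphs converge. Every subsequence has a further subsequence with $\sum\|u_k-u\|_{W^{1,2}}^2<\infty$. For it, almost every line in each direction is good, by Fubini's theorem.

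\begin{lemm}\label{lem:admissible}
Let $(u_k)$ be admissible for $u$. Then $u_k\to u$ locally uniformly, and for each compact $K\subset B$ there is $C$ such that
\[
\int_K|\det D^2(\eta\cdot u_k)|\,dx\leq C|\eta|^2\quad\text{for all $k$ and $\eta$}.
\]
\end{lemm}

\begin{proof}
Let $\chi\geq0$ be a test function equal to $1$ on $K$. By \eqref{eq:weakdet}, we have $|\int\chi\det D^2(\eta\cdot u_k)|\leq C|\eta|^2$. Since $|s|=2s^+-s$, the integral bound follows.

For uniform convergence we may pass to a subsequence as above. Let $T\subset B$ be a closed rectangle with sides on good lines. Alexandrov's maximum principle \cite[Lemma 9.2]{GT01} gives, for smooth $v$,
\[
\max_Tv\leq\max_{\partial T}v+\diam(T)\Bigl(\frac1\pi\int_T(\det D^2v)^+\Bigr)^{1/2}.
\]
Applying this to $\eta\cdot u_k$ for $|\eta|=1$, we get $\limsup\max_T|u_k-u|\leq\osc_Tu+C\diam(T)$. The constant is uniform for $T$ in a compact subset of $B$. Now cover $K$ by small rectangles.
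\end{proof}

\subsection{Surfaces of bounded curvature}

We refer to \cite{AZ67,Res93} for the general theory. We use the following convergence theorem; see \cite[Chapters IV and VII]{AZ67} or \cite[Sections 6.2 and 8.1]{Res93}.

\begin{thm}\label{thm:AZ}
Let $d$ be a length metric on a closed rectangle $Q$ that induces the usual topology. Suppose that $d$ is the uniform limit of smooth Riemannian distances on $Q$ whose curvature measures satisfy $\sup_k|\omega_k|(Q)<\infty$. Then $d$ has bounded curvature in $\Int Q$, and $\omega_k$ converges weakly in $\Int Q$ to its curvature measure.
\end{thm}

A closed Jordan domain $D$ with boundary length $\ell$ in a surface of bounded curvature satisfies Alexandrov's isoperimetric inequality
\begin{equation}\label{eq:iso}
\ell^2\geq2\bigl(2\pi-\omega^+(D)\bigr)\Area(D);
\end{equation}
see \cite{Res93} and \cite[\S2]{BZ88}. If $D$ is Riemannian with piecewise smooth boundary and $\omega^+(D)\leq\pi$, then
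\begin{equation}\label{eq:inradius}
\dist(x,\partial D)\leq\ell/\pi\quad\text{for all }x\in D.
\end{equation}
Indeed, \eqref{eq:iso} and the coarea formula show that a ball of radius $t$ in the interior of $D$ has area at least $\pi t^2/2$, while $\Area(D)\leq\ell^2/2\pi$.

\section{Approximating scalar functions}\label{sec:scalar}

We place a membrane between two obstacles close to the graph. The obstacles are the sup- and inf-convolutions of \cite{LL86}, shifted past each other.

\begin{prop}\label{prop:scalar}
Let $v\in C^1(\Omega)$ with $M_v$ locally finite, and let $B\Subset\Omega$ be an open disk. There are smooth functions $v_k\to v$ in $C^1(\overline B)$ such that $(\det D^2v_k)^+\,dx$ converges weakly in $B$ to a measure $\alpha\leq M_v$. In particular, $(v_k)$ is admissible for $v$.
\end{prop}

\begin{proof}
After multiplying by a cutoff equal to $1$ near $\overline B$, we may assume that $v\in C_c^1(\R^2)$. Let $L>0$ bound $|\nabla v|$ and let $\varpi$ be the modulus of continuity of $\nabla v$.

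\smallskip\noindent\textit{Step 1: The obstacle problem.}
For $0<t<1$, set
\begin{align*}
a(x)&=\max_y\Bigl(v(y)-\frac{|x-y|^2}{2t}\Bigr)-L^2t,\\
b(x)&=\min_y\Bigl(v(y)+\frac{|x-y|^2}{2t}\Bigr)+L^2t.
\end{align*}
A point $y$ realizing the maximum satisfies $y=x+t\nabla v(y)$, and $\nabla a(x)=\nabla v(y)$ wherever $a$ is differentiable. The function $a+|x|^2/2t$ is convex. These facts and their counterparts for $b$ give
\[
v-L^2t\leq a<v<b\leq v+L^2t,\qquad\Delta a\geq-2/t,\qquad\Delta b\leq2/t,
\]
the last two in the sense of distributions. Also, $\nabla a$ and $\nabla b$ are within $\varpi(Lt)$ of $\nabla v$ almost everywhere.

Fix an open disk $B_1$ containing $\overline B$ and the closed $L$-neighborhood of the support of $v$. There is $F\in W^{2,3}(B_1)$, vanishing on $\partial B_1$, such that $a\leq F\leq b$ and
\begin{equation}\label{eq:obstacle}
\Delta F\geq0\text{ a.e.\ on }\{F>a\},\qquad\Delta F\leq0\text{ a.e.\ on }\{F<b\}.
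\end{equation}
We recall the standard construction \cite[Chapter IV]{KS80}. For $0<\eps<\min(b-a)$, let $\vartheta(s)=\min\{1,(1+s/\eps)^+\}$. By Schauder's fixed point theorem, the equation
\[
\Delta F_\eps=\frac2t\bigl(\vartheta(F_\eps-b)-\vartheta(a-F_\eps)\bigr)
\]
has a solution with zero boundary values. The functions $a-F_\eps$ and $F_\eps-b$ are subharmonic where positive, so $a\leq F_\eps\leq b$. The solutions are bounded in $W^{2,3}$, and a weak limit as $\eps\to0$ satisfies \eqref{eq:obstacle}.

\smallskip\noindent\textit{Step 2: Convergence of the gradients.}
By \eqref{eq:obstacle},
\[
\int\nabla F\cdot\nabla(F-v)=-\int(F-v)\Delta F\leq0.
\]
Thus $\|\nabla F\|_2\leq\|\nabla v\|_2$. Since $F\to v$ uniformly as $t\to0$, it follows that $\nabla F\to\nabla v$ in $L^2(B_1)$.

Fix $x_0\in\overline B$, a unit vector $e$, and a small $r>0$. Put $c=\partial_ev(x_0)+\varpi(r)+\varpi(Lt)$, so that $\partial_ea,\partial_eb,\partial_ev\leq c$ in $B(x_0,r)$. For $0<s<r$, consider $Z(x)=F(x+se)-F(x)-cs$ on $B(x_0,r-s)$. Where $Z>0$ we have
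\[
F(x+se)>a(x)+cs\geq a(x+se),\qquad F(x)<b(x+se)-cs\leq b(x).
\]
Hence $Z^+$ is subharmonic, by \eqref{eq:obstacle}. Divide its mean value inequality by $s$ and let $s\to0$ to obtain
\[
(\partial_eF(x_0)-c)^+\leq\frac1{\pi r^2}\int_{B(x_0,r)}|\nabla F-\nabla v|.
\]
Letting $t\to0$ and then $r\to0$ shows that $\nabla F\to\nabla v$ uniformly on $\overline B$.

\smallskip\noindent\textit{Step 3: The determinant.}
The map $\nabla F$ is differentiable almost everywhere. Suppose that $D^2F(x)$ is negative definite, and put $p=\nabla F(x)$. Outside a null set of such points, \eqref{eq:obstacle} gives $F(x)=a(x)$, so $a^p$ has a strict local maximum at $x$. Let $y$ realize the maximum defining $a(x)$. Then
\[
v^p(y+z)-v^p(y)\leq a^p(x+z)-a^p(x)\quad\text{for all }z.
\]
Thus $y$ is a strict local maximum of $v^p$, and $y=x+tp$. Similarly, almost every $x$ with $D^2F(x)$ positive definite gives a strict local minimum of $v^p$ at $x-tp$. For fixed $p$ this correspondence is injective. The area formula now yields
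\[
\int_K(\det D^2F)^+\,dx\leq M_v(\{y:\dist(y,K)\leq Lt\})
\]
for compact $K\subset B$ and small $t$. Take $t=1/k$, let $v_k$ be a sufficiently fine mollification of $F$, and pass to a subsequence.
\end{proof}

\section{The Hessian determinant as a measure}\label{sec:hessian}

\subsection{Counting saddle points}

The next lemma prevents negative curvature from concentrating on a small set of slopes. Its proof uses the pairing of critical points familiar from persistent homology \cite{ELZ02}.

\begin{lemm}\label{lem:saddles}
Let $v$ be smooth near $Q=[-r,r]^2$, with $|\nabla v|\leq L$ on $Q$. Suppose that each side of $Q$ is divided into $l$ segments, on each of which $\nabla v$ oscillates by at most $\eps$. Let $K\subset Q$ be compact with $\dist(K,\partial Q)\geq c>0$. For every Borel set $E\subset\R^2$,
\begin{multline*}
\int_{K\cap\{\nabla v\in E\}}(\det D^2v)^-\,dx\\
\leq\int_{Q\cap\{\nabla v\in E\}}(\det D^2v)^+\,dx+4(l+1)|E|+\frac{16Lr\eps}{c}.
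\end{multline*}
\end{lemm}

\begin{proof}
We may assume that $E\subset[-L,L]^2$. Write $h=v^p$. Call $p$ \textit{generic} if
\begin{itemize}
\item the critical points of $h$ in $Q$ are nondegenerate and avoid $\partial Q$;
\item those of its restrictions to the sides are nondegenerate and avoid the corners;
\item $h$ takes distinct values at all these points and at the corners.
\end{itemize}
The first two conditions hold on an open set of full measure, by Sard's theorem. There the points in question depend smoothly on $p$, and the value of $h$ at such a point $x(p)$ has $p$-gradient $-x(p)$. Distinct points give distinct gradients, so the generic set is also open and has full measure.

For generic $p$, follow the set $Q\cap\{h\geq s\}$ as $s$ decreases. Its first Betti number starts and ends at zero, and it decreases only at interior local minima, by one each time. Each saddle either increases this number or joins two components. So there are no more saddles of the first kind than interior minima. Pair each saddle of the second kind with the lower of the highest points of the two components. That point is a local maximum of $h|_Q$, and it is used at most once. Consequently,
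\[
\#\{\text{saddles in }K\}\leq\#\{\text{extrema in }\Int Q\}+4+\sum_SN_S(p),
\]
where $N_S(p)$ counts the saddles in $K$ paired with an interior point of the side $S$. By the area formula, it remains to prove
\begin{equation}\label{eq:side}
\int_EN_S(p)\,dp\leq l|E|+4Lr\eps/c.
\end{equation}

By symmetry, take $S=Q\cap\{x_1=r\}$. Fix the second coordinate $p_2$ of a generic slope. Up to an additive constant, $h|_S$ does not depend on $p_1$. Let $z_1,\dots,z_J$ be its local maxima in the interior of $S$. Define
\[
D_j(p_1)=\inf\,\max\bigl(h(z_j)-h\bigr),
\]
where the maximum is taken along a path, and the infimum is over paths in $Q$ from $z_j$ to a point with $h>h(z_j)$. Define $P_j$ in the same way using paths in $S$. We set $\inf\emptyset=\infty$. Then $0\leq D_j\leq P_j$, and $P_j$ is independent of $p_1$.

For each $y\in Q$, the $p_1$-derivative of $h(z_j)-h(y)$ is $-(r-y_1)\leq0$. Hence $D_j$ is nonincreasing. If $p$ is generic and $z_j$ is paired with a saddle $x\in K$, then $D_j=h(z_j)-h(x)$. The pairing persists for nearby slopes, so $D_j'(p_1)=-(r-x_1)\leq-c$. The set of these $p_1$ therefore has length at most $P_j/c$. Writing $E_{p_2}$ for the slice of $E$, we obtain
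\begin{equation}\label{eq:slices}
\int_EN_S(p)\,dp\leq\int_{-L}^L\sum_j\min\{|E_{p_2}|,P_j/c\}\,dp_2.
\end{equation}

Let $T$ be one of the $l$ segments of $S$, and set aside the highest $z_j$ in $T$. For a level $s$, consider the remaining $z_j\in T$ with $h(z_j)-P_j<s<h(z_j)$. These points and the one set aside lie in different components of $S\cap\{h\geq s\}$. Thus $h|_T$ crosses the level $s$ at least that many times in each direction. Integrating in $s$, the sum of $P_j$ over the remaining points is at most
\[
\min\Bigl\{\int_T(\partial_2h)^+,\ \int_T(\partial_2h)^-\Bigr\}\leq\eps\operatorname{length}(T).
\]
The sum in \eqref{eq:slices} is therefore at most $l|E_{p_2}|+2r\eps/c$, which proves \eqref{eq:side}.
\end{proof}

\subsection{Identification of the measure}

\begin{prop}\label{prop:hessian}
Let $v\in C^1(\Omega)$ with $M_v$ locally finite, and let $B\Subset\Omega$ be an open disk. The following hold in $B$.
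\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{item:positive} $\Lambda_v$ is a signed Radon measure without atoms, and $\Lambda_v^+=M_v$.
\item\label{item:index} $\Lambda_v=\int_{\R^2}\Lambda^p\,dp$, where $\Lambda^p$ is a signed measure concentrated on $\{\nabla v=p\}$. For almost every $p$, we have $\Lambda^p(\{x\})=\ind(v^p,x)$ at every isolated critical point $x$ of $v^p$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $v_k$ and $\alpha$ from Proposition~\ref{prop:scalar}. By Lemma~\ref{lem:admissible}, we may assume that $(\det D^2v_k)^-\,dx$ converges weakly to a Radon measure $\beta$. Then $\Lambda_v=\alpha-\beta\leq M_v$.

Let $N\subset\R^2$ be a compact null set and $E\supset N$ a bounded open set. Let $Q\subset B$ be a closed square and $K\subset\Int Q$ a smaller one. Given $\eps>0$, Lemma~\ref{lem:saddles} applies to all $v_k$ with $k$ large, with the same $l$ and $L$. Since $\nabla v_k\to\nabla v$ uniformly,
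\[
\beta(\Int K\cap\{\nabla v\in N\})\leq M_v(Q\cap\{\nabla v\in\overline E\})+4(l+1)|E|+C\eps,
\]
where $C$ is independent of $\eps$ and $E$. Shrink $E$ to $N$ and then let $\eps\to0$. The right side tends to zero. Thus $\beta$, like $\alpha$, vanishes on the preimage under $\nabla v$ of every null set. In particular, neither measure has atoms, and we can disintegrate
\[
\alpha=\int\alpha^p\,dp,\qquad\beta=\int\beta^p\,dp,
\]
with Radon measures $\alpha^p,\beta^p$ concentrated on $\{\nabla v=p\}$. Put $\Lambda^p=\alpha^p-\beta^p$.

For $\chi_1,\chi_2\in C_c(B)$, the area formula and the uniform convergence of the gradients give
\begin{equation}\label{eq:counts}
\sum_{\text{extrema of }v_k^p}\chi_1-\sum_{\text{saddles of }v_k^p}\chi_2\ \longrightarrow\ \int\chi_1\,d\alpha^p-\int\chi_2\,d\beta^p
\end{equation}
as distributions in $p$. Hence an integer upper or lower bound for the left side, valid almost everywhere in a disk $O$ for all large $k$, holds for the right side almost everywhere in $O$. For each pair of rational disks $D'\Subset D\Subset B$, fix a continuous cutoff between $1_{D'}$ and $1_D$. We use only these cutoffs and rational disks $O$, so a single null set of slopes accounts for all exceptions. Let $p$ lie outside it.

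Suppose that $x$ is an isolated critical point of $v^p$. Choose $x\in D'\Subset D$ with no other critical point in $\overline D$, and use the corresponding cutoff as both $\chi_1$ and $\chi_2$. By stability of degree, the left side of \eqref{eq:counts} equals $\ind(v^p,x)$ for large $k$ and almost all slopes near $p$. This proves \ref{item:index}.

Now let $x$ be a strict local maximum of $v^p$, not necessarily an isolated critical point. Choose arbitrarily small rational disks $x\in D_1\Subset D_2\Subset D_3\Subset D_4$ such that
\[
\min_{\overline{D_2}}v^p>\max_{\partial D_3}v^p.
\]
The same inequality holds for $v_k^{p'}$ when $k$ is large and $p'$ is near $p$. A regular level curve of this function then bounds a Jordan domain between $D_2$ and $D_3$, in which the indices sum to $1$. So for almost every such $p'$, the extrema in $D_3$ outnumber the saddles in $D_2$. By \eqref{eq:counts}, $\alpha^p(D_4)\geq1+\beta^p(D_1)$. Shrinking the disks gives $\Lambda^p(\{x\})\geq1$. The same applies to minima. Since each $v^p$ has at most countably many strict local extrema, integration in $p$ yields $\Lambda_v^+\geq M_v$. This proves \ref{item:positive}.
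\end{proof}

\begin{cor}\label{cor:dominate}
In the setting of Theorem~\ref{thm:approx}, the measure $M_{u_\eta}$ is locally finite for almost every $\eta$. There is a finite measure $\kappa_*$ on $B$ without atoms such that
\[
M_{u_\eta}\leq|\Lambda_{u_\eta}|\leq|\eta|^2\kappa_*\quad\text{in $B$, for almost every }\eta\in\R^m.
\]
\end{cor}

\begin{proof}
The first assertion follows from \eqref{eq:mu}. Among the vectors for which it holds, choose $\eta_1,\dots,\eta_N$ so that the matrices $\eta_i\eta_i^T$ form a basis of the symmetric matrices. By \eqref{eq:weakdet}, $\Lambda_{u_\eta}$ depends linearly on $\eta\eta^T$. Apply Proposition~\ref{prop:hessian} on a disk slightly larger than $B$, and take $\kappa_*=C\sum_i|\Lambda_{u_{\eta_i}}|$ with $C$ large.
\end{proof}

\section{Approximating in arbitrary codimension}\label{sec:vector}

Let $u$ and $B=B(0,R)$ be as in Theorem~\ref{thm:approx}. After cutting off away from $\overline B$, we regard $u$ as an element of $C_c^1(\R^2,\R^m)$, with $|Du|\leq L$. Take $\kappa_*$ from Corollary~\ref{cor:dominate} and put
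\[
\kappa_k=1+2\kappa_**\rho_{1/k},\qquad\kappa=dx+2\kappa_*.
\]
Then $\kappa_k\,dx\to\kappa$ weakly, and $\kappa$ has no atoms.

\subsection{The elliptic equation}

Let $\mathcal A_k$ be the set of pairs $(\sigma,\nu)$ of smooth maps on $\R^2$ such that $\sigma$ takes values in the symmetric positive semidefinite $2\times2$ matrices, $\nu$ takes values in $\R^m$, and
\[
|\nu|\leq2\sqrt{\kappa_k\det\sigma}.
\]
This is a convex cone, because $\sqrt{\det}$ is concave and homogeneous of degree one. Write $\sigma^\#=\partial_i\partial_j\sigma_{ij}$, with summation over repeated indices. Let $\mathcal C_k$ consist of the pairs in $\mathcal A_k$ with $\sigma^\#\leq0$ on $\overline B$.

For $\psi\in W_0^{1,2}(B,\R^m)$, extended by zero, define
\[
J(\sigma,\nu;\psi)=\int\Bigl(\psi\cdot\nu+\partial_j(\sigma_{ij}\psi)\cdot\partial_i\bigl(u-\tfrac12\psi\bigr)\Bigr)dx.
\]
This is linear in $(\sigma,\nu)$. Integration by parts gives
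\begin{equation}\label{eq:energy}
\int\partial_j(\sigma_{ij}\psi)\cdot\partial_i\psi\,dx=\int\Bigl(\sigma:D\psi^TD\psi-\tfrac12\sigma^\#|\psi|^2\Bigr)dx,
\end{equation}
so $J$ is concave in $\psi$ when $(\sigma,\nu)\in\mathcal C_k$. Set
\[
\eps_k=\inf_{(\sigma,\nu)\in\mathcal C_k}\ \sup_\psi J(I+\sigma,\nu;\psi).
\]
These numbers are finite and nonnegative.

\begin{prop}\label{prop:gap}
We have $\eps_k\to0$ as $k\to\infty$.
\end{prop}

We first show how this implies the approximation theorem.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose $(\sigma,\nu)\in\mathcal C_k$ with $\sup_\psi J(a,\nu;\psi)\leq\eps_k+1/k$, where $a=I+\sigma$. By \eqref{eq:energy} and the Lax--Milgram theorem, there is $e\in W_0^{1,2}(B,\R^m)$ such that
\[
\int\partial_j(a_{ij}\psi)\cdot\partial_ie\,dx=\int\bigl(\psi\cdot\nu+\partial_j(a_{ij}\psi)\cdot\partial_iu\bigr)dx
\]
for all $\psi$. Taking $\psi=e$ gives
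\[
\tfrac12\|De\|_2^2\leq J(a,\nu;e)\leq\eps_k+1/k.
\]
Thus the maps $u_k=u-e$ converge to $u$ in $W^{1,2}(B)$. Each solves $a:D^2u_k=\nu$ weakly, and so is smooth in $B$. Every symmetric $2\times2$ matrix $S$ satisfies $4\det a\det S\leq(a:S)^2$. Hence
\[
\det D^2(\eta\cdot u_k)\leq\frac{(\eta\cdot\nu)^2}{4\det a}\leq|\eta|^2\kappa_k.
\]
The sequence is admissible, and Lemma~\ref{lem:admissible} gives the remaining assertions.
\end{proof}

\subsection{The dual problem}

\begin{lemm}\label{lem:dual}
For each $k$ there are $\psi\in W_0^{1,2}(B,\R^m)$ and a finite measure $g\geq\frac14|\psi|^2\,dx$ supported in $\overline B$ with the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{item:nontrivial} $\int D\psi:Du\,dx-\frac12\|D\psi\|_2^2\geq\eps_k$.
\item\label{item:P} Define distributions on $\R^2$ by
\[
w=\nabla g-Du^T\psi,\qquad P=\sym(Dw+Du^TD\psi)-\tfrac12D\psi^TD\psi.
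\]
Then $\langle P,\sigma\rangle\geq2\int|\psi|\sqrt{\kappa_k\det\sigma}\,dx$ for every smooth field $\sigma\geq0$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $(\sigma,\nu)\in\mathcal C_k$, the function $J(I+\sigma,\nu;\cdot)$ is continuous and concave, and its superlevel sets are weakly compact. Apply the minimax theorem \cite{Sio58} on the convex hull of finitely many pairs. It shows that the sets $\{\psi:J(I+\sigma,\nu;\psi)\geq\eps_k\}$ have the finite intersection property. Let $\psi$ belong to all of them. The pair $(0,0)$ gives \ref{item:nontrivial}. Since $\mathcal C_k$ is a cone, $J(\sigma,\nu;\psi)\geq0$ on $\mathcal C_k$.

It follows that the convex cone
\[
\bigl\{\bigl(\sigma^\#|_{\overline B},J(\sigma,\nu;\psi)\bigr):(\sigma,\nu)\in\mathcal A_k\bigr\}\subset C(\overline B)\times\R
\]
misses the open convex cone of pairs whose entries are both strictly negative. By the Hahn--Banach theorem, there are a measure $\lambda\geq0$ on $\overline B$ and a number $c\geq0$, not both zero, such that
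\[
\int\sigma^\#\,d\lambda+cJ(\sigma,\nu;\psi)\geq0\quad\text{on }\mathcal A_k.
\]
A field equal to $(R^2+1-|x|^2)I$ near $\overline B$ has $\sigma^\#=-4$ there. Thus $c>0$, and we may take $c=1$.

Put $g=\lambda+\frac14|\psi|^2\,dx$. By \eqref{eq:energy}, the last inequality reads $\langle P,\sigma\rangle\geq-\int\psi\cdot\nu\,dx$. For positive definite $\sigma$, taking the supremum over the allowed $\nu$ gives \ref{item:P}. For general $\sigma\geq0$, apply this to $\sigma+sI$ and let $s\to0$.
\end{proof}

Let a subscript $t$ denote convolution with $\rho_t$. Testing \ref{item:P} with $\sigma=\rho_t(x-\cdot)S$, where $S\geq0$ is constant, gives $S:P_t\geq2\sqrt{\det S}\,(\sqrt{\kappa_k}|\psi|)_t$. Since $S$ is arbitrary,
\begin{equation}\label{eq:Pt}
P_t\geq0,\qquad\det P_t\geq\bigl((\sqrt{\kappa_k}|\psi|)_t\bigr)^2.
\end{equation}
Suppose that $A$ is a constant matrix and $|Du-A|\leq\delta$ on $B(x,t)$. On this disk,
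\[
\sym\bigl((Du-A)^TD\psi\bigr)\leq\delta^2I+\tfrac14D\psi^TD\psi.
\]
The definition of $P$ and Jensen's inequality then give
\begin{equation}\label{eq:monotone}
\sym D(w_t+A^T\psi_t)+\delta^2I\geq P_t+\tfrac14D\psi_t^TD\psi_t\quad\text{at }x.
\end{equation}

\begin{lemm}\label{lem:regularity}
In Lemma~\ref{lem:dual}, the field $w$ is bounded, $\psi$ is $\frac12$-H\"older continuous, and $g$ is a Lipschitz function on $\R^2$. The bounds depend only on $L$ and $R$.
\end{lemm}

\begin{proof}
Integrate \eqref{eq:monotone}, with $A=0$ and $\delta=L$, along a segment. We get
\[
(w_t(y)-w_t(x))\cdot(y-x)+L^2|y-x|^2\geq\tfrac14|\psi_t(y)-\psi_t(x)|^2.
\]
Let $t<1$, so that $w_t$ and $\psi_t$ vanish outside $B(0,R+1)$. If $w_t(x)\neq0$, take $y=x+(2R+2)w_t(x)/|w_t(x)|$. Then $w_t(y)=0$, and hence $|w_t(x)|\leq L^2(2R+2)$. The same inequality now gives a uniform H\"older bound for $\psi_t$. Let $t\to0$. Finally, $\nabla g=w+Du^T\psi$ is bounded.
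\end{proof}

\subsection{Proof of Proposition~\ref{prop:gap}}

Suppose that $\eps_k\geq\eps>0$ along a subsequence. Write $\psi_k,g_k,w_k,P_k$ for the objects of Lemma~\ref{lem:dual}. We reach a contradiction by counting supporting slopes, in the spirit of Alexandrov's maximum principle.

\smallskip\noindent\textit{Step 1: A strict maximum.}
By Lemmas~\ref{lem:dual} and~\ref{lem:regularity}, we may assume that $g_k\to g$ and $\psi_k\to\psi$ uniformly, and that $\psi_k\to\psi$ weakly in $W^{1,2}$. Then $\int D\psi:Du\geq\eps$, so $\psi$ is not identically zero. Since $g\geq\frac14|\psi|^2$, we have $\max g>0$. Also, $g=0$ on $\partial B$.

Choose $\theta>0$ with $2\theta R^2<\max g$. The maximum of $g+2\theta|x|^2$ over $\overline B$ is attained at some $x_0\in B$. Put
\[
q(x)=2\theta|x|^2-\theta|x-x_0|^2,\qquad G=g+q.
\]
Then $D^2q=2\theta I$, and $x_0$ is the only maximum point of $G$ in $\overline B$.

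Let $A=Du(x_0)$, $\widetilde u(x)=u(x)-Ax$, and $\eta_0=\psi(x_0)$. Fix $s\in(0,1)$ such that
\begin{equation}\label{eq:s}
(1+2s)^2(1-s)^{-m-2}\leq2.
\end{equation}
Since $Du$ is continuous, there is a closed disk $B'\subset B$ centered at $x_0$ such that $|D\widetilde u|\leq s\sqrt\theta$ near $B'$. If $\eta_0\neq0$, we also require $|\psi-\eta_0|\leq s|\eta_0|$ on $B'$.

\smallskip\noindent\textit{Step 2: Supporting affine functions.}
Let a hat denote mollification at a scale $t_k\to0$. We choose $t_k$ so small that \eqref{eq:Pt} gives $\det\widehat P_k\geq\kappa_k|\psi_k|^2-1/k$ on $B'$. Set
\[
W_k=\widehat w_k+A^T\widehat\psi_k+\nabla q,\qquad G_k=\widehat g_k+q.
\]
The maps $W_k$ are smooth and uniformly bounded on $B'$. Uniformly on $B'$, we have $G_k\to G$, $\widehat\psi_k\to\psi$, and
\begin{equation}\label{eq:gradG}
\nabla G_k=W_k+D\widetilde u^T\widehat\psi_k+o(1).
\end{equation}
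For large $k$, \eqref{eq:monotone} with $\delta=s\sqrt\theta$ gives
\begin{equation}\label{eq:DW}
\sym DW_k\geq\widehat P_k+\tfrac14D\widehat\psi_k^TD\widehat\psi_k+\theta I\quad\text{on }B'.
\end{equation}
Consequently, for $x,y\in B'$,
\begin{equation}\label{eq:twopoint}
\begin{split}
(W_k(y)-W_k(x))\cdot(y-x)&\geq\tfrac14|\widehat\psi_k(y)-\widehat\psi_k(x)|^2+\theta|y-x|^2\\
&\geq\sqrt\theta\,|\widehat\psi_k(y)-\widehat\psi_k(x)|\,|y-x|.
\end{split}
\end{equation}
Apply this to $x$ and a point $z$ of the segment $[x,y]$. As $|D\widetilde u|\leq\sqrt\theta$, we find
\[
\Bigl(W_k(z)-W_k(x)+D\widetilde u(z)^T\bigl(\widehat\psi_k(z)-\widehat\psi_k(x)\bigr)\Bigr)\cdot(y-x)\geq0.
\]
Integrating along the segment and using \eqref{eq:gradG} yields
\[
G_k(y)-G_k(x)\geq W_k(x)\cdot(y-x)+\widehat\psi_k(x)\cdot(\widetilde u(y)-\widetilde u(x))-o(1).
\]

Pass to a subsequence for which the graphs of $W_k|_{B'}$ converge in the Hausdorff sense to a compact set $\Gamma\subset B'\times\R^2$. It projects onto $B'$. For $(x,p)\in\Gamma$ and $y\in B'$,
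\begin{equation}\label{eq:support}
G(y)-G(x)\geq p\cdot(y-x)+\psi(x)\cdot(\widetilde u(y)-\widetilde u(x)).
\end{equation}
In particular $\eta_0\neq0$. Otherwise an affine function of $y$ would support $G$ from below at its strict maximum $x_0$.

For $K\subset B'$, write $\Gamma(K)=\{p:(x,p)\in\Gamma\text{ for some }x\in K\}$. By \eqref{eq:twopoint}, there is a $\theta^{-1/2}$-Lipschitz map $\Psi\colon\Gamma(B')\to\R^m$ with $\Psi(p)=\psi(x)$ for all $(x,p)\in\Gamma$. The same inequality shows that $W_k$ is injective on $B'$. By \eqref{eq:DW},
\[
\det DW_k\geq\det\sym DW_k\geq\kappa_k|\psi_k|^2-1/k.
\]
If $K$ is compact, then $W_k(K)$ eventually lies in any given neighborhood of $\Gamma(K)$. Changing variables and passing to the limit, we obtain
\begin{equation}\label{eq:lower}
|\Gamma(K)|\geq\int_{\Int K}|\psi|^2\,d\kappa\geq(1-s)^2|\eta_0|^2\kappa(\Int K).
\end{equation}

\smallskip\noindent\textit{Step 3: Counting local maxima.}
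Choose $c$ with $\max_{\partial B'}G<c<G(x_0)$, and let $U=\{x\in B':G(x)>c\}$. This is a nonempty open set, and $G=c$ on $\partial U$. Fix a nonempty compact set $K\subset U$, and put
\[
H_{p,\eta}(y)=p\cdot y+\eta\cdot\widetilde u(y).
\]
If $x\in K$, $(x,p)\in\Gamma$, and $\eta=\Psi(p)$, then \eqref{eq:support} gives
\[
\max_{\partial U}H_{p,\eta}\leq H_{p,\eta}(x)-\bigl(\min_KG-c\bigr).
\]
Hence there is $0<r\leq s|\eta_0|$ such that, for all $(p,\eta)$ in the compact set
\[
N=\{(p,\eta):p\in\Gamma(K),\ |\eta-\Psi(p)|\leq r\},
\]
the maximum of $H_{p,\eta}$ over $\overline U$ is attained only in $U$. The maximum point is unique for almost every $(p,\eta)$. Indeed, each maximum point $y$ gives a subgradient $(y,\widetilde u(y))$ of the convex function $(p,\eta)\mapsto\max_{\overline U}H_{p,\eta}$. A unique maximum point $y$ is a strict local maximum of $u_\eta^{A^T\eta-p}=H_{p,\eta}$, and $p=-D\widetilde u(y)^T\eta$.

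For $y\in U$, let $T_y=\{\eta:(-D\widetilde u(y)^T\eta,\eta)\in N\}$. Fubini's theorem and Corollary~\ref{cor:dominate} give
\[
|N|\leq\int_{\R^m}M_{u_\eta}(\{y\in U:\eta\in T_y\})\,d\eta\leq\int_U\int_{T_y}|\eta|^2\,d\eta\,d\kappa_*(y).
\]
For $\eta,\eta'\in T_y$, the bounds on $\Psi$ and $D\widetilde u$ imply
\[
|\eta|\leq(1+2s)|\eta_0|,\qquad|\eta-\eta'|\leq2r+s|\eta-\eta'|.
\]
Let $b$ be the volume of a ball of radius $r$ in $\R^m$. The isodiametric inequality gives $|T_y|\leq(1-s)^{-m}b$, while $|N|=b\,|\Gamma(K)|$. Therefore
\[
|\Gamma(K)|\leq(1+2s)^2(1-s)^{-m}|\eta_0|^2\kappa_*(U).
\]
Together with \eqref{eq:lower} and \eqref{eq:s}, this shows that $\kappa(\Int K)\leq2\kappa_*(U)$. Exhausting $U$ by compact sets, we get
\[
|U|+2\kappa_*(U)=\kappa(U)\leq2\kappa_*(U).
\]
This is impossible, since $|U|>0$ and $\kappa_*$ is finite.\qed

\section{Intrinsic curvature}\label{sec:intrinsic}

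\subsection{Convergence of the metrics}

\begin{lemm}\label{lem:metrics}
Let $(u_k)$ be admissible for $u\in C^1(\Omega,\R^m)$ on $B$. Then the graph of $u|_B$ is a surface of bounded curvature, and the curvature measures $\omega_k$ of the graphs of $u_k$ converge weakly in $B$ to its curvature measure.
\end{lemm}

\begin{proof}
It suffices to treat a subsequence for which almost every line in each direction is good. Let $Q\subset B$ be a closed rectangle with sides on good lines. Put $f(x)=(x,u(x))$ and $f_k(x)=(x,u_k(x))$, and let $d$ and $d_k$ be the length metrics that they induce on $Q$. By \eqref{eq:smooth} and Lemma~\ref{lem:admissible}, the numbers $|\omega_k|(Q)$ are bounded and $\omega_k^+\leq m\kappa_k\,dx$. The interiors of these rectangles cover $B$. By Theorem~\ref{thm:AZ}, we only need to show that $d_k\to d$ uniformly.

Fix $0<\eps<1/2$, and let $\kappa$ be the weak limit of $\kappa_k\,dx$. Since $\kappa$ has no atoms, we can cut $Q$ along good lines into finitely many closed rectangles $T$ such that $m\kappa(T)<\pi$ and $\partial T$ has $d$-length less than $\eps$. For large $k$, inequality \eqref{eq:inradius} shows that each $T$ has $d_k$-diameter at most $2\eps$. For each pair $T,T'$, fix a polygonal path in $Q$ from $T$ to $T'$, with sides on good lines and $d$-length less than $\dist_d(T,T')+\eps$. The lengths of these finitely many paths converge. Hence $d_k\leq d+6\eps$ for large $k$.

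Since $u$ is $C^1$, there is $r>0$ such that $|x-y|\leq r$ implies
\[
d(x,y)\leq\eps,\qquad|f(x)-f(y)|\geq(1-\eps)d(x,y).
\]
By uniform convergence, for large $k$ we have $|f_k(x)-f_k(y)|\geq(1-2\eps)d(x,y)$ whenever $|x-y|=r$. Every path in $Q$ splits into finitely many pieces with endpoints at Euclidean distance $r$, followed by one with endpoints at distance at most $r$. Thus $d_k\geq(1-2\eps)(d-\eps)$ for large $k$.
\end{proof}

The curvature measure of the limit does not depend on the admissible sequence. This lets us transfer information from the sequence of Proposition~\ref{prop:scalar}, whose gradients converge uniformly, to any other.

\begin{lemm}\label{lem:transfer}
Let $v\in C^1(\Omega)$ with $M_v$ locally finite, and let $(v_k)$ be admissible for $v$ on $B$. For every continuous $\varphi\colon\R^2\to\R$ vanishing at infinity,
\[
\varphi(\nabla v_k)\det D^2v_k\,dx\to\varphi(\nabla v)\,\Lambda_v\quad\text{weakly in }B.
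\]
\end{lemm}

\begin{proof}
Let $\varphi_0(z)=(1+|z|^2)^{-3/2}$ and $p\in\R^2$. The sequence $(v_k^p)$ is admissible for $v^p$, and the graph of $v_k^p$ has curvature measure $\varphi_0(\nabla v_k-p)\det D^2v_k\,dx$. By Lemma~\ref{lem:metrics}, these measures converge to a limit determined by $v$ and $p$. Computing it with the sequence of Proposition~\ref{prop:scalar} gives $\varphi_0(\nabla v-p)\Lambda_v$.

So the conclusion holds for all translates of $\varphi_0$. This function is a multiple of the Poisson kernel, and its Fourier transform has no zeros. Its translates therefore span a dense subspace of $C_0(\R^2)$. The integral bound in Lemma~\ref{lem:admissible} extends the conclusion to all $\varphi$.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{thm:bic}]
The assertions are local. We may assume that the surface is the graph of $u\in C^1(\Omega,\R^m)$, with $m=n-2$, and work in a disk $B\Subset\Omega$. Theorem~\ref{thm:approx} provides an admissible sequence $(u_k)$. By Lemma~\ref{lem:metrics}, the graph has bounded curvature and $\omega_k\to\omega$ weakly.

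For almost every $\eta$, Lemma~\ref{lem:transfer} applies to $\eta\cdot u_k$ and $\varphi(z)=e^{-|z|^2/2}$. Test \eqref{eq:smooth} for $u_k$ against a function in $C_c(B)$. By Lemma~\ref{lem:admissible}, dominated convergence applies to the integral in $\eta$. We conclude that
\begin{equation}\label{eq:omega}
\omega(E)=\int_{\R^m}\int_Ee^{-|\nabla u_\eta|^2/2}\,d\Lambda_{u_\eta}\,d\gamma(\eta)
\end{equation}
for Borel sets $E\subset B$. Since $\Lambda_{u_\eta}\leq M_{u_\eta}$ for almost every $\eta$, comparison with \eqref{eq:mu} gives $\omega\leq\mu^+$. Hence $\omega^+\leq\mu^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
By additivity, we may assume that $E$ lies in a disk $B$ as above. Substituting Proposition~\ref{prop:hessian}\ref{item:index} into \eqref{eq:omega} gives
\[
\omega(E)=\int_{\R^m}\int_{\R^2}e^{-|p|^2/2}\sum_{x\in E,\ \nabla u_\eta(x)=p}\ind(u_\eta^p,x)\,dp\,d\gamma(\eta).
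\]
The sum and the integrals converge absolutely, because $|\Lambda_{u_\eta}|\leq|\eta|^2\kappa_*$. The sum depends only on the direction of $(-p,\eta)$, and $e^{-|p|^2/2}\,dp\,d\gamma(\eta)$ is $2\pi$ times the standard Gaussian measure on $\R^n$. This proves the formula.

If $\tau$ is locally finite, then so is $\mu^+$, and almost every height function has finitely many critical points in each compact set. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:iso} and~\ref{cor:saddle}]
The first corollary follows from \eqref{eq:iso} and $\omega^+\leq\mu^+$. In the second, $\mu^+=0$, so the surface has bounded curvature with $\omega\leq0$. Such a surface is locally $\mathrm{CAT}(0)$; see \cite{Res93} and \cite[Section 8]{LW18}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Example: Strict inequality in codimension two}
For $n=3$, formula \eqref{eq:omega} and Proposition~\ref{prop:hessian}\ref{item:positive} give $\omega^+=\mu^+$. This fails for $n\geq4$. The torus $S^1\times S^1\subset\R^4$ is flat, while almost every height function has one maximum and one minimum. Thus $\omega=0$ and $\mu^+(X)=4\pi$.

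\subsection{Example: No gain of regularity}
Let $c\colon\R\to\R^m$ be any $C^1$ map, and put $u(x)=c(x_1)$. The function $u_\eta^p$ can have a critical point only when $p_2=0$, so $\tau=0$. Our hypotheses therefore give no modulus of continuity and no fractional differentiability for the tangent plane.

\subsection{Example: Coordinate projections do not suffice}
Let $a\in C^1(\R)$ be such that $a'$ has infinite variation on every interval, and put $u(x)=(a(x_1),a(x_2))$. The graph of each component is a cylinder with $\tau=0$. However, if $\eta_1\eta_2\neq0$, then any strict local maxima of the two functions $\eta_ia(x_i)-p_ix_i$ combine to a strict local maximum of $u_\eta^p$. On every interval, the number of strict local maxima of each function has infinite integral in $p_i$. So $\mu^+$ is infinite on every nonempty open set. The graph of $u$ is a product of two curves and is flat. Thus bounded intrinsic curvature does not imply the hypothesis of Theorem~\ref{thm:bic}.

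\begin{thebibliography}{99}

\bibitem{AZ67} A.~D. Aleksandrov and V.~A. Zalgaller, \textit{Intrinsic geometry of surfaces}, Transl. Math. Monogr. 15, Amer. Math. Soc., 1967.

\bibitem{Ban67} T.~Banchoff, Critical points and curvature for embedded polyhedra, \textit{J. Differential Geom.} 1 (1967), 245--256.

\bibitem{Bur68} Yu.~D. Burago, Isoperimetric type inequalities in the theory of surfaces of bounded exterior curvature, \textit{Zap. Nauchn. Sem. LOMI} 10 (1968), 3--202.

\bibitem{BS92} Yu.~D. Burago and S.~Z. Shefel', The geometry of surfaces in Euclidean spaces, in \textit{Geometry III}, Encyclopaedia Math. Sci. 48, Springer, 1992, 1--85.

\bibitem{BZ88} Yu.~D. Burago and V.~A. Zalgaller, \textit{Geometric inequalities}, Springer, 1988.

\bibitem{CL57} S.-S. Chern and R.~K. Lashof, On the total curvature of immersed manifolds, \textit{Amer. J. Math.} 79 (1957), 306--318.

\bibitem{CDS12} S.~Conti, C.~De Lellis, and L.~Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \textit{Nonlinear partial differential equations}, Abel Symp. 7, Springer, 2012, 83--116.

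\bibitem{ELZ02} H.~Edelsbrunner, D.~Letscher, and A.~Zomorodian, Topological persistence and simplification, \textit{Discrete Comput. Geom.} 28 (2002), 511--533.

\bibitem{FS13} J.~H.~G. Fu and R.~C. Scott, Piecewise linear approximation of smooth functions of two variables, arXiv:1305.2220.

\bibitem{GHRS26} M.~Ghomi, J.~A. Hoisington, M.~Raffaelli, and J.~I. Stavroulakis, Total absolute curvature and rigidity of surfaces in Cartan--Hadamard manifolds, arXiv:2604.25024.

\bibitem{GT01} D.~Gilbarg and N.~S. Trudinger, \textit{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Iwa01} T.~Iwaniec, On the concept of the weak Jacobian and Hessian, in \textit{Papers on analysis}, Rep. Univ. Jyv\"askyl\"a Dep. Math. Stat. 83, 2001, 181--205.

\bibitem{KS80} D.~Kinderlehrer and G.~Stampacchia, \textit{An introduction to variational inequalities and their applications}, Academic Press, 1980.

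\bibitem{Koh26} S.~C. Kohlmeier, Nowhere locally metric-minimising saddle surfaces, arXiv:2610.10908.

\bibitem{Kui55} N.~H. Kuiper, On $C^1$-isometric imbeddings I, II, \textit{Indag. Math.} 17 (1955), 545--556, 683--689.

\bibitem{LL86} J.-M. Lasry and P.-L. Lions, A remark on regularization in Hilbert spaces, \textit{Israel J. Math.} 55 (1986), 257--266.

\bibitem{LW18} A.~Lytchak and S.~Wenger, Isoperimetric characterization of upper curvature bounds, \textit{Acta Math.} 221 (2018), 159--202.

\bibitem{MS95} S.~M\"uller and V.~\v{S}ver\'ak, On surfaces of finite total curvature, \textit{J. Differential Geom.} 42 (1995), 229--258.

\bibitem{Nas54} J.~Nash, $C^1$ isometric imbeddings, \textit{Ann. of Math.} 60 (1954), 383--396.

\bibitem{NN26} I.~Newell and L.~Nguyen, Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity, arXiv:2607.02412.

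\bibitem{Pak22} M.~R. Pakzad, Convexity of weakly regular surfaces of distributional nonnegative intrinsic curvature, arXiv:2206.09224.

\bibitem{PS19} A.~Petrunin and S.~Stadler, Metric-minimizing surfaces revisited, \textit{Geom. Topol.} 23 (2019), 3111--3139.

\bibitem{Pog73} A.~V. Pogorelov, \textit{Extrinsic geometry of convex surfaces}, Transl. Math. Monogr. 35, Amer. Math. Soc., 1973.

\bibitem{Res93} Yu.~G. Reshetnyak, Two-dimensional manifolds of bounded curvature, in \textit{Geometry IV}, Encyclopaedia Math. Sci. 70, Springer, 1993, 3--163.

\bibitem{She64} S.~Z. Shefel', On the intrinsic geometry of saddle surfaces, \textit{Sibirsk. Mat. Zh.} 5 (1964), 1382--1396.

\bibitem{She75} S.~Z. Shefel', $C^1$-smooth surfaces of bounded positive extrinsic curvature, \textit{Siberian Math. J.} 16 (1975), 863--864.

\bibitem{Sio58} M.~Sion, On general minimax theorems, \textit{Pacific J. Math.} 8 (1958), 171--176.

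\end{thebibliography}

\end{document}
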